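\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ii}{{\rm i}}
\newcommand{\ee}{{\rm e}}
\newcommand{\dd}{{\rm d}}
\newcommand{\vx}{{\bf x}}
\newcommand{\vy}{{\bf y}}
\newcommand{\vz}{{\bf z}}
\newcommand{\vp}{{\bf p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cY}{{\mathcal Y}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Analytic Langlands correspondence in genus one]{A kernel function
proof of the analytic Langlands correspondence for $PGL_N$ on an elliptic
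curve with a mirabolic point}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the analytic Langlands correspondence of Etingof, Frenkel and
Kazhdan for the basic Hecke operators of $PGL_N$, for every $N\geq 2$, on a
complex elliptic curve with a line marked in one fiber. These operators are
integral operators built from Langmann's kernel function for the elliptic
Calogero-Sutherland model. We show that they are compact, normal and commute,
that their joint spectrum is simple, and that it is in bijection with the
opers having real monodromy. We also determine their eigenvalues.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec1}
Langmann's solution of the elliptic Calogero-Sutherland (eCS) model
\cite{L1,L2} rests on an explicit function $F(\vx,\vy)^\lambda$ on which the
Hamiltonian acts in the same way in $\vx$ and in $\vy$. Eigenfunctions are
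extracted from it by Fourier transformation. In this paper we let the
particles move on the whole complex torus, and we use the same function to
settle a case of the analytic Langlands conjectures in every rank. We first
recall these conjectures, then define the operators we study, and then
describe the differential equations which label their spectrum.

\bigskip

{\bf The analytic Langlands conjectures.} Following proposals of Braverman and
Kazhdan \cite{BK}, Kontsevich \cite{Ko} and Teschner \cite{Te}, Etingof,
Frenkel and Kazhdan defined Hecke operators on square integrable
half-densities on the moduli space of $G$-bundles on a curve
\cite{EFK1,EFK2}; see \cite{EFK4} for ramified and twisted versions. They
conjectured that these operators are compact, normal and commuting, with zero
common kernel. For complex curves they also conjectured that the joint
eigenfunctions diagonalize the quantum Hitchin system and are labeled by the
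opers for the dual group which have real monodromy.

For $PGL_2$ on $\PP^1$ with parabolic points they proved compactness and showed
that the spectrum embeds in the set of real opers. They proved that every real
oper occurs when there are four or five points \cite{EFK3}. Related results in
rank one can be found in \cite{Be,AT}. We are not aware of an earlier proof of
the correspondence in a non-trivial example for a simple group of higher rank.

\bigskip

{\bf A definition of the Hecke operators.} Let $E=\C/\Lambda$ be an elliptic
curve with Weierstrass functions $\sigma,\zeta,\wp$, and let $N\geq2$. For
$\vx,\vy\in\C^N$ we put $\Delta(\vx)=\prod_{j<k}\sigma(x_j-x_k)$ and
\begin{equation}
F(\vx,\vy)=\frac{\Delta(\vx)\Delta(-\vy)}{\prod_{j,k=1}^N\sigma(y_k-x_j)},
\qquad K=\sigma(w)F,\qquad w=\sum_{j=1}^N(y_j-x_j). \label{F}
\end{equation}
The function $K$ is elliptic in each variable. Let $\cH\subset L^2(E^N)$ be the
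space of symmetric functions invariant under simultaneous translation of all
variables. For $\Re\lambda=1/2$ and $w\in E\setminus\{0\}$ we define an operator
on $\cH$ by
\begin{equation}
(H_w\Psi)(\vx)=\int_{\sum_j(y_j-x_j)=w}|K(\vx,\vy)|^{2\lambda}\,\Psi(\vy)\,
\dd^2y_1\cdots\dd^2y_{N-1}. \label{H}
\end{equation}

For $\lambda=1/2$ this is the Hecke operator of an elementary modification at
$w$, acting on $PGL_N$-bundles of degree zero with a line in the fiber over $0$
(a {\em mirabolic} structure). We recall the dictionary, although our proofs
use only (\ref{H}); cf.\ \cite{LOZ}. A general such bundle is a sum of line
bundles with parameters $x_j$, with the line spanned by $(1,\ldots,1)$. Modify
it at $w$ along a covector, and restore the degree by a modification at $0$
along the marked line. The result has parameters $y_k$, and it is mapped to the
original bundle by the matrix in (\ref{Frob}) below, with $z$ replaced by $-z$.
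Thus $\sum_j(y_j-x_j)=w$, and the covector has components
$v_j=\prod_k\sigma(x_j-y_k)$, up to factors depending only on $\vx$. The
definition in \cite{EFK2} turns the volume form $\dd\vy$ into a section of the
squared canonical bundle of the space $\PP^{N-1}$ of covectors. This section
acquires simple poles on the hyperplanes $v_j=0$, where the modified bundle has
automorphisms, and by (\ref{Jac}) below it is $K\,\dd\vy^{2}$. On
half-densities this gives (\ref{H}). Other values of $\lambda$ give a unitary
twist.

\bigskip

{\bf The eCS model and its opers.} The quantum Hitchin system in this example
is the eCS model \cite{GN,Ne}. Its commuting Hamiltonians $D_k$ are given by
\cite{OS}
\begin{equation}
D(u)=\sum_{k=0}^N u^{N-k}D_k=\sum_{\mathfrak m}\;
\prod_{\{j,k\}\in\mathfrak m}\lambda(\lambda-1)\wp(x_j-x_k)
\prod_{l\notin\mathfrak m}(u-\partial_l). \label{D}
\end{equation}
Here $\mathfrak m$ runs over all sets of disjoint pairs in $\{1,\ldots,N\}$, the
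index $l$ runs over the unpaired elements, and $\partial_l$ is the holomorphic
derivative in $x_l$. The usual Hamiltonian is $2D_2-D_1^2$, and the formal
transposes are $D_k^t=(-1)^kD_k$.

Let $\cT$ be the set of polynomials $T(u)=u^N+T_2u^{N-2}+\cdots+T_N$, and put
$T^*(u)=(-1)^NT(-u)$. Let $X\subset E^N$ be the set of points with distinct
coordinates. The symbols of the $D_k$ are, up to sign, the elementary symmetric
polynomials. Hence the equations $D(u)\psi=T(u)\psi$ define a flat connection
of rank $N!$ on $X$. We write $M_T$ for the space of its local holomorphic
solutions, regarded as a representation of the braid group $\pi_1(X/S_N)$.

By an {\em oper} we mean an operator
$L=\partial_w^N+a_2\partial_w^{N-2}+\cdots+a_N$ with elliptic coefficients,
holomorphic outside $\Lambda$, such that $w^{1-\lambda}Lw^{\lambda}$ has
holomorphic coefficients at $w=0$. Its exponents there are
\begin{equation}
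\lambda,\ \lambda+1,\ \ldots,\ \lambda+N-2\quad\mbox{ and }\quad
(N-1)(1-\lambda). \label{expo}
\end{equation}
We call $L$ {\em real} if its monodromy is conjugate into $SL_N(\R)$. For any
polynomial $S$ we set
\begin{equation}
(L_Sf)(w)=S(\partial_\eps)\bigl[\Omega(w,\eps)f(w+\eps)\bigr]_{\eps=0},\qquad
\Omega(w,\eps)=\frac{\sigma(w+\lambda\eps)}
{\sigma(w+\eps)^{\lambda}\sigma(w)^{1-\lambda}}. \label{L}
\end{equation}
This is a quantization of the spectral curve in \cite{DP}; cf.\ \cite{NPS}.
Since
$\log\Omega=\sum_{k\geq2}(\lambda-\lambda^k)\wp^{(k-2)}(w)\eps^k/k!$, the
coefficients of $L_S$ are elliptic, and those of
$\sigma^{1-\lambda}L_S\sigma^\lambda$ are entire. The opers are exactly the $L_T$
with $T\in\cT$. Indeed, the leading coefficient of $L-L_S$ is elliptic with at
most one simple pole, hence constant, so it can be removed by changing $S$.

We write $V_T$ for the monodromy representation of $L_T$, and we add a
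superscript $\lambda$ when needed. From (\ref{L}) we get
\begin{equation}
L_S^tf=S(\partial_\eps)\bigl[\Omega(w-\eps,\eps)f(w-\eps)\bigr]_{\eps=0},\qquad
(L_T^\lambda)^t=(-1)^NL_{T^*}^{1-\lambda}. \label{Lt}
\end{equation}
In particular $V_{T^*}^{1-\lambda}$ is the dual representation
$(V_T^\lambda)^\vee$.

\bigskip

{\bf Plan of the paper.} Section~\ref{sec2} contains the theorem and its proof,
apart from one lemma on monodromy. This lemma is proved in Section~\ref{sec3}.
Section~\ref{sec4} contains a few remarks.

\section{Solution of the spectral problem}
\label{sec2}
For a bounded function $\beta$ on $E$, and a smooth cutoff $\chi$ with small
support which equals $1$ near $0$, we write
\begin{equation}
\hat\beta(\xi)=\int\chi(w)|\sigma(w)|^{-2\lambda}\beta(w)\,
\ee^{\xi w-\bar\xi\bar w}\,\dd^2w .
\end{equation}

\begin{theorem}
\label{thm1}
Let $N\geq2$ and $\Re\lambda=1/2$.

{\rm (a)} The operators $H_w$ are compact and normal, they commute, and their
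common kernel is zero. Their joint eigenspaces are one-dimensional and span
$\cH$.

{\rm (b)} For each joint eigenfunction $\Psi$ there is a $T\in\cT$ such that
\begin{equation}
D(u)\Psi=T(u)\Psi,\qquad D(u)\bar\Psi=T^*(u)\bar\Psi\quad\mbox{ on }X.
\label{eig}
\end{equation}
The map $\C\Psi\mapsto L_T$ is a bijection from the set of joint eigenspaces
onto the set of real opers.

{\rm (c)} The eigenvalue $\beta(w)$ of $H_w$ on $\Psi$ is the unique single-valued
solution of $L_T\beta=L_T^t\bar\beta=0$ on $E\setminus\{0\}$ such that
\begin{equation}
\hat\beta(\xi)\sim N!\left(\frac{\pi\Gamma(1-\lambda)}{\Gamma(\lambda)}\right)^N
|\xi|^{-2N(1-\lambda)}\qquad(\xi\to\infty). \label{norm}
\end{equation}

{\rm (d)} If $\Phi$ is a symmetric, translation invariant function on $X$ such
that $\Phi$ and $\bar\Phi$ are eigenfunctions of all the $D_k$, then $\Phi$ lies in
$\cH$ and is a joint eigenfunction of the $H_w$.
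\end{theorem}

Note that (d) assumes no growth condition and no relation between the two sets
of eigenvalues. The proof uses the following facts.

\begin{lemma}
\label{lemma0}
Let $\Re\lambda=1/2$ and $T\in\cT$.

{\rm (i)} $V_T$ is irreducible, and the monodromy $C$ around $w=0$ satisfies
$\rank(C-\ee^{2\pi\ii\lambda})=1$.

{\rm (ii)} Let $d(x)$ be the distance from $x$ to $\Lambda$, and
$\delta(\vx)=\prod_{j<k}d(x_j-x_k)$. There is an $\eta>0$ such that every
$\psi\in M_T$ is $O(\delta^\eta)$ near the diagonals, in any region where the
arguments of the small differences $x_j-x_k$ stay bounded.

{\rm (iii)} $M_T$ is irreducible.

{\rm (iv)} If $T'\in\cT$ and $V_T\cong\overline{V_{T'}}$, then
$M_T^\vee\cong\overline{M_{T'^*}}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm1}]
There are four steps.

\bigskip

{\bf Step 1: Two identities for the kernel function.} We use Frobenius'
determinant formula and its residue at $z=0$,
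\begin{gather}
\det\left[\frac{\sigma(z+y_k-x_j)}{\sigma(z)\sigma(y_k-x_j)}\right]_{j,k=1}^N
=\frac{\sigma(z+w)}{\sigma(z)}F(\vx,\vy), \label{Frob}\\
K(\vx,\vy)=\sum_{P\in S_N}{\rm sgn}(P)\sum_{l=1}^N\prod_{j\neq l}
\zeta(y_{Pj}-x_j). \label{FS}
\end{gather}

\begin{lemma}
\label{lemma1}
Let $\lambda\in\C$, let $\varphi$ be a smooth function of $w=\sum_j(y_j-x_j)$, and
write $L_j$ for $L_S$ with $S=u^j$. Away from the zeros and poles of $K$,
\begin{gather}
D_k(\vx)\bigl[\varphi K^\lambda\bigr]=D_k^t(\vy)\bigl[\varphi K^\lambda\bigr],
\label{Id1}\\
\sum_{k=0}^ND_k(\vx)\bigl[(L_{N-k}^t\varphi)K^\lambda\bigr]=0. \label{Id2}
\end{gather}
\end{lemma}

For $k=2$, (\ref{Id1}) is Langmann's identity. For its extension to the higher
Hamiltonians see \cite{R,HR}. We obtain both identities by reducing to
$\lambda=1$.

\begin{proof}
Put $p_l=\partial_l\log F$. For $j\neq k$ we have
$\partial_j\partial_k\log F=\wp(x_j-x_k)$, and derivatives of $\log F$ in three
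distinct $x$-variables vanish. Thus applying (\ref{D}) to $F^\lambda$ replaces
$\partial_l$ by $\lambda p_l$ and adds $\lambda\wp$ to the weight of each pair.
This weight becomes $\lambda^2\wp$, and so
\begin{equation}
F^{-\lambda}D(\lambda u)F^\lambda=\lambda^NQ(u),\qquad
Q(u)=F^{-1}\prod_{l=1}^N(u-\partial_l)F. \label{scale}
\end{equation}
The same holds for the transposed operators in $\vy$, with
$\tilde Q(u)=F^{-1}\prod_l(u+\partial_{y_l})F$.

The operators $\prod_l(u-\partial_{x_l})$ and $\prod_l(u+\partial_{y_l})$ agree on
each term of the determinant (\ref{Frob}). Hence
$(Q-\tilde Q)(u+\partial_z)\sigma(z+w)=0$ for all $z$. The derivatives of $\sigma$
are linearly independent, so $Q=\tilde Q$. This is (\ref{Id1}) for $F^\lambda$. An
extra factor depending only on $w$ shifts $u$ by $\partial_w$ on both sides, and
(\ref{Id1}) follows.

Each term of (\ref{FS}) is independent of some $x_l$. So
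$\partial_1\cdots\partial_NK=0$, which says that $Q(\partial_z)\sigma(z)$ vanishes
at $z=w$. By (\ref{Lt}), the left side of (\ref{Id2}) is
\[
D(\partial_\eps)\bigl[(\sigma^{\lambda-1}\varphi)(w-\eps)\,
\sigma(w-(1-\lambda)\eps)\,F^\lambda\bigr]_{\eps=0}.
\]
Each $\partial_\eps-\partial_l$ annihilates the first factor, and acts on the
second as $\lambda$ times differentiation. By (\ref{scale}) the result is a
multiple of $Q(\partial_z)\sigma(z)|_{z=w}=0$.
\end{proof}

{\bf Step 2: Compactness and commutativity.} The kernel in (\ref{H}) has
modulus $|K|$, and (\ref{FS}) gives
\begin{equation}
|K(\vx,\vy)|\leq{\rm const}\sum_{P,l}\prod_{j\neq l}d(y_{Pj}-x_j)^{-1}.
\label{bound}
\end{equation}
Since $1/d\in L^{3/2}(E)$, the kernel is bounded in $L^{3/2}$ as a function of
either argument, uniformly in the other one and in $w$. By Schur's test $H_w$ is
bounded, and it is a norm limit, uniformly in $w$, of operators on $E^N/E$ with
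continuous kernels. Hence $H_w$ is compact and norm continuous in $w$.

We claim that $H_wH_{w'}^*=H_{w'}^*H_w$. For $w=w'$ this is normality, and
Fuglede's theorem then gives $H_wH_{w'}=H_{w'}H_w$. Since
$\bar\lambda=1-\lambda$, we have to show that, for almost all $\vx,\vx'$ with
$\sum_j(x_j'-x_j)=w-w'$,
\begin{equation}
\int|K(\vx,\vy)|^{2\lambda}|K(\vx',\vy)|^{2-2\lambda}
=\int|K(\tilde\vy,\vx)|^{2-2\lambda}|K(\tilde\vy,\vx')|^{2\lambda}, \label{comm}
\end{equation}
where $\sum_j(y_j-x_j)=w=\sum_j(x'_j-\tilde y_j)$. By (\ref{bound}) both integrals
converge absolutely almost everywhere. We choose lifts to $\C$ such that all
these linear relations hold exactly.

Write $(a_1,\ldots,a_{2N})=(\vx,\vx')$ and $R(z)=\prod_m\sigma(z-a_m)$. The
functions $h=\prod_k\sigma(z-y_k)$ and $\tilde h=\prod_k\sigma(z-\tilde y_k)$ each
cover, $N!$ times, the projectivization of an $N$-dimensional space of theta
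functions. Put $v_m=h(a_m)$ and $\tilde v_m=\tilde h(a_m)/R'(a_m)$. Since
$h\tilde h/R$ is elliptic, $\sum_mv_m\tilde v_m=0$. Since $w\notin\Lambda$, the
first $N$ of the $v_m$ and the last $N$ of the $\tilde v_m$ are linear coordinates
on the two spaces. So there is a matrix $G$ with
\[
v_{N+j}=\sum_{k=1}^NG_{jk}v_k,\qquad \tilde v_k=-\sum_{j=1}^NG_{jk}\tilde v_{N+j}.
\]
Let $\omega$ be the contraction of $\dd v_1\wedge\cdots\wedge\dd v_N$ with the Euler
vector field, and define $\tilde\omega$ likewise from
$\tilde v_{N+1},\ldots,\tilde v_{2N}$. Logarithmic differentiation of the $v_j$
gives the bordered determinant of the $\zeta(y_k-x_j)$, which is (\ref{FS}). Thus
\begin{equation}
\frac{\omega}{v_1\cdots v_N}=\pm K(\vx,\vy)\,\dd y_1\wedge\cdots\wedge\dd y_{N-1},
\label{Jac}
\end{equation}
and similarly for $\tilde\omega$. We also have
$\prod_jR'(x_j)/R'(x_j')=\pm\Delta(\vx)^2/\Delta(\vx')^2$. It follows that the two
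sides of (\ref{comm}) are the common factor
$N!\,|\sigma(w)\Delta(\vx)/\sigma(w')\Delta(\vx')|^{2\lambda-2}$ times
\[
I=\int_{\PP^{N-1}}\prod_{m=1}^{2N}|v_m|^{-2\alpha_m}|\omega|^2
\quad\mbox{ and }\quad
\tilde I=\int_{\PP^{N-1}}\prod_{m=1}^{2N}|\tilde v_m|^{2\alpha_m-2}|\tilde\omega|^2,
\]
where $\alpha_m=\lambda$ for $m\leq N$ and $\alpha_m=1-\lambda$ for $m>N$.

The equality $I=\tilde I$ is an instance of the duality of Gelfand and Graev
\cite{GG}, and it can be checked as follows. Since $\sum_m\alpha_m=N$, Feynman's
parametrization expresses the integrand of $I$ through
$(\sum_ms_m|v_m|^2)^{-N}$. The integral over $\PP^{N-1}$ of this power of a
Hermitian form is a constant divided by its determinant. Hence
\[
I=\frac{c_N}{\prod_m\Gamma(\alpha_m)}\int_{\R_+^{2N}/\R_+}
\frac{\prod_ms_m^{\alpha_m}\;\dd^\times s}{\det(s'+G^\dagger s''G)},
\]
where $s'$ and $s''$ are the diagonal matrices formed from the first and the last
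$N$ parameters. For $\tilde I$ we get the same expression with $1-\alpha_m$ and
$\det(s''+\bar Gs'G^t)$. The Gamma factors agree, and $s_m\to1/s_m$ turns one
integral into the other.

Thus $\cH$ is the orthogonal sum of joint eigenspaces of the $H_w$, where for the
moment we count the common kernel as one of them.

\bigskip

{\bf Step 3: Fourier transformation of the eigenvalue.} Let $\Psi\neq0$ and
$H_w\Psi=\beta(w)\Psi$ for all $w$.

\begin{lemma}
\label{lemma2}
The function $\beta$ satisfies (\ref{norm}). The distributions
$L_0\beta,\ldots,L_{N-1}\beta$ on $E\setminus\{0\}$ are linearly independent.
\end{lemma}

\begin{proof}
Choose a smooth function $g$ with $\int g\Psi=1$, supported in a product of small
discs $U_j$ with disjoint closures. Near $w=0$, the function
$|\sigma|^{-2\lambda}\beta$ is the push-forward of
$g(\vx)\Psi(\vy)|F|^{2\lambda}$ under $(\vx,\vy)\mapsto w$. We split this integral
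by a partition of unity in $\vy$.

Suppose first that some $U_j$ stays at a fixed distance from all the $y_k$. Then we
can replace the variable $x_j$ by $w$. All $w$-derivatives of the integrand are
$O(|\Psi F|)$, which is integrable in the other variables by (\ref{Frob}). This
part is therefore smooth in $w$.

In the remaining part there is exactly one $y_k$ near each $U_j$, and the $N!$
possible labelings contribute equally. With $\vz=\vy-\vx$, the function
$z_1\cdots z_NF$ is holomorphic and non-zero there, and it equals $1$ at $\vz=0$.
Integrating over $\vy$ first, we obtain the push-forward under
$\vz\mapsto\sum_jz_j$ of
\[
a(\vz)\prod_{j=1}^N|z_j|^{-2\lambda},\qquad a\in C_c^\infty(\C^N),\quad a(0)=N!.
\]
The Fourier transform of $|z|^{-2\lambda}$ is
$\pi\Gamma(1-\lambda)\Gamma(\lambda)^{-1}|\xi|^{2\lambda-2}$. Expanding $a$ in a
Taylor series, we see that $\hat\beta$ has an asymptotic expansion in homogeneous
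terms, which may be differentiated, and whose first term is (\ref{norm}).

Now let $S$ be monic of degree $n<N$. Under scaling at $w=0$, the leading part of
$\sigma^{1-\lambda}L_S\sigma^\lambda$ is $w\partial^n+n\lambda\partial^{n-1}$. Apply
the full operator to $\chi|\sigma|^{-2\lambda}\beta$. The Fourier transform of the
result has as leading term a non-zero multiple of
\[
(n-N)(1-\lambda)\,\xi^{n-1}|\xi|^{-2N(1-\lambda)} .
\]
If $L_S\beta$ vanished outside $0$, this Fourier transform would be a polynomial in
$\xi,\bar\xi$ plus a rapidly decreasing function. This is impossible.
\end{proof}

In particular $\beta\neq0$, so the common kernel is zero.

Let $\varphi\in C_c^\infty(E\setminus\{0\})$, $g\in C_c^\infty(X)$ and $\vy\in X$.
Then
\[
\sum_{k=0}^N\int_{E^N}(D_k^tg)(\vx)\,(L_{N-k}^t\varphi)(w)\,
|K(\vx,\vy)|^{2\lambda}\,\dd^{2N}x=0 .
\]
For large negative $\Re\lambda$ this follows from (\ref{Id2}) by partial
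integration, and the left side is holomorphic for $\Re\lambda<1$. Integrating
against $\Psi(\vy)$ we get
\begin{equation}
\sum_{k=0}^N(L_{N-k}\beta)(w)\,(D_k\Psi)(\vx)=0 \label{Bax}
\end{equation}
as distributions on $(E\setminus\{0\})\times X$. Since $D_0=1$,
Lemma~\ref{lemma2} shows that each $D_k\Psi$ is a multiple of $\Psi$. So
$D(u)\Psi=T(u)\Psi$ for some $T\in\cT$, and (\ref{Bax}) becomes $L_T\beta=0$. By the
same lemma $T$ is determined by $\beta$.

Complex conjugation replaces $\lambda$ by $1-\lambda$ in (\ref{H}), and this does not
change $D(u)$. Hence also $D(u)\bar\Psi=\tilde T(u)\bar\Psi$ and
$L_{\tilde T}^{1-\lambda}\bar\beta=0$ for some $\tilde T\in\cT$.

\bigskip

{\bf Step 4: Orthogonality and completeness.} A symmetric function $\Psi$ on $X$
with $D(u)\Psi=T(u)\Psi$ and $D(u)\bar\Psi=\tilde T(u)\bar\Psi$ is the same thing
as a braid group invariant in $M_T\otimes\overline{M_{\tilde T}}$. Let $\Psi$ and
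$\Phi$ be two such functions, with arbitrary eigenvalues. They are bounded by
Lemma~\ref{lemma0}(ii). We claim that
\begin{equation}
\int_X(D_k\Psi)\,\bar\Phi=(-1)^k\int_X\Psi\,D_k\bar\Phi. \label{Green}
\end{equation}

Let $d_l$ be the distance from $x_l$ to its nearest neighbor. Cauchy's estimate on
the polydisc with radii $d_l/3$ gives
\begin{equation}
\Bigl|\prod_{l\in J}\partial_l\,\Psi\Bigr|\leq{\rm const}\;\delta^{2\eta}
\prod_{l\in J}d_l^{-1} \label{Cauchy}
\end{equation}
for every set $J$ of distinct indices. Let
$\chi_r=\prod_{j<k}[1-\chi(d(x_j-x_k)/r)]$. Its derivative in $x_l$ vanishes unless
$d_l=O(r)$, so $\chi_r\Psi$ satisfies (\ref{Cauchy}) uniformly in $r$. Each index
occurs only once in each term of (\ref{D}), and therefore
$|D_k(\chi_r\Psi)|\leq{\rm const}\,\delta^{2\eta}\prod_ld_l^{-1}$. This function is
integrable. Indeed, the edges joining particles to their nearest neighbors form a
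forest for almost all $\vx$, and each edge is counted at most twice. Equation
(\ref{Green}) holds for $\chi_r\Psi$, and we let $r\to0$ by dominated convergence.

Taking $\Phi=\Psi$ in (\ref{Green}) gives $\tilde T=T^*$, which proves (\ref{eig}).
It then follows from (\ref{Green}) that solutions of (\ref{eig}) with different $T$
are orthogonal. By Lemma~\ref{lemma0}(iii) and Schur's lemma, each $T$ has at most
one solution up to a factor. As $\beta$ determines $T$, the joint eigenspaces are
one-dimensional, and the map in (b) is injective. This completes (a). A function as
in (d) lies in $\cH$ and cannot be orthogonal to all joint eigenfunctions of the
$H_w$. So it has the same $T$ as one of them and is proportional to it. This proves
(d).

By (\ref{Lt}), the equations for $\beta$ are $L_T\beta=L_T^t\bar\beta=0$. Thus
$\beta$ is a non-zero invariant in $V_T\otimes\overline{V_T^\vee}$. By
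Lemma~\ref{lemma0}(i) it is unique up to a factor, which proves (c). It defines an
antilinear automorphism of $V_T$, whose square is a scalar. Since
$\ee^{2\pi\ii\lambda}$ is real, this automorphism preserves the image of
$C-\ee^{2\pi\ii\lambda}$, which is a line. Hence the scalar is positive and $L_T$ is
real.

Conversely, let $L_T$ be real. By Lemma~\ref{lemma0}(iv) with $T'=T$, there is a
non-zero invariant in $M_T\otimes\overline{M_{T^*}}$. By (d) it is a joint
eigenfunction of the $H_w$. This completes (b).
\end{proof}

\section{Monodromy of the elliptic Calogero-Sutherland system}
\label{sec3}
We now prove Lemma~\ref{lemma0}. For (iv) we will need non-real values of $\lambda$
off the line $\Re\lambda=1/2$, so $\lambda$ is arbitrary unless stated otherwise.

\bigskip

{\bf Step 1:} {\it Statement {\rm (i)} holds if $\lambda=1/2$ or
$\lambda\notin\R$.}

\medskip

The operator $w^{1-\lambda}L_Tw^\lambda$ has holomorphic coefficients, and the
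leading one has a simple zero. It therefore has $N-1$ independent holomorphic
solutions at $0$. So $\rank(C-t)\leq1$, where $t=\ee^{2\pi\ii\lambda}$. If (i) fails,
then $C=t$ on a subrepresentation or a quotient of some dimension $n>0$. By
(\ref{Lt}) we may assume it is a subrepresentation. As $C$ is a commutator, $t^n=1$,
which excludes $\lambda\notin\R$.

For $\lambda=1/2$, the subrepresentation has a basis of solutions with distinct
exponents in $1/2+\Z$, all at least $1/2$ by (\ref{expo}). Their Wronskian $W$ has
order at least $n/2$ at $0$, and it is holomorphic elsewhere. So the residues of the
elliptic function $W'/W$ have a positive sum, which is impossible.

\bigskip

{\bf Step 2:} {\it When $n\geq2$ particles collide, the leading exponents of the
solutions $\psi\in M_T$ have the form
\begin{equation}
\mu=(1-\lambda)j+\lambda j',\qquad j,j'\in\Bigl\{0,1,\ldots,\binom n2\Bigr\},
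\quad(j,j')\neq(0,0). \label{mu}
\end{equation}
In particular {\rm (ii)} holds.}

\medskip

Choose a homogeneous basis $b_1,\ldots,b_{N!}$ of $\C[\vp]=\C[p_1,\ldots,p_N]$ over
the symmetric polynomials. The functions $b_i(\partial)\psi$ satisfy a first order
system. Its coefficients are weighted homogeneous polynomials in the $T_k$ (weight
$k$) and the $\wp^{(m)}(x_j-x_k)$ (weight $m+2$). If we multiply the $i$-th
component by $d_*^{\deg b_i}$, where $d_*=\min_ld_l$, the coefficients become
$O(1/d_*)$. Moving the particles of each cluster apart horizontally, in the order of
their real parts, we reach a fixed compact subset of $X$ along a path with
$\int|\dd\vx|/d_*=O(1+|\log d_*|)$. Thus $\psi$ has moderate growth.

Now blow up the diagonals as in \cite{FM}. The boundary has normal crossings, with
one component for each subset of $n\geq2$ particles. Near any point, $\psi$ is a
finite sum of meromorphic functions times powers and logarithms of the boundary
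coordinates \cite{De}. Let $\rho$ be the size of a cluster of $n$ particles. For
$k\leq n$, the part of $D_k$ of degree $-k$ in $\rho$ is the $n$-particle operator
$D_k^{\rm rat}$ obtained by replacing $\wp(x)$ by $x^{-2}$. In each class of
exponents modulo $\Z$, take the lowest term of $\psi$ with its highest power of
$\log\rho$. It gives a homogeneous solution of
\begin{equation}
D_1^{\rm rat}\psi_0=\cdots=D_n^{\rm rat}\psi_0=0. \label{rat}
\end{equation}

For $n=2$, take $\rho=x_1-x_2$. Then $D_2$ is
$-\partial_\rho^2+\lambda(\lambda-1)\rho^{-2}$ plus an operator in the other
variables whose coefficients are holomorphic and even in $\rho$. Comparing powers of
$\rho$ gives
\begin{equation}
\psi=\rho^\lambda a+\rho^{1-\lambda}a'\quad(2\lambda\notin\Z),\qquad
\psi=\rho^{1/2}(a+a'\log\rho)\quad(\lambda=1/2), \label{pair}
\end{equation}
with $a,a'$ holomorphic and even in $\rho$. So the half twists $\tau$ in the braid
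group obey the Hecke relation
\begin{equation}
(\tau-\kappa)(\tau+\kappa^{-1})=0,\qquad\kappa=\ee^{\pi\ii(1-\lambda)}. \label{Hecke}
\end{equation}

The same relation holds for the system (\ref{rat}). The Euler operator acts on its
$n!$-dimensional solution space, and its characteristic polynomial depends
polynomially on $\lambda$. If $\mu$ is a root, then $\ee^{2\pi\ii\mu}$ is an
eigenvalue of the full twist in the Hecke algebra, hence an even power of $\kappa$.
This holds for uncountably many $\lambda$, so the roots are, identically in $\lambda$,
of the form $(1-\lambda)j+\lambda j'$ with $j,j'\in\Z$.

For $\lambda=0$ and $\lambda=1$ the solutions of (\ref{rat}) are the $S_n$-harmonic
polynomials. Their degrees lie between $0$ and $\binom n2$, and degree $0$ occurs
once. The only root with $j=0$ therefore belongs to $\prod_{j<k}(x_j-x_k)^\lambda$,
which solves (\ref{rat}) by the argument for (\ref{scale}). This root has
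$j'=\binom n2$, and (\ref{mu}) is proved. For $\Re\lambda=1/2$, all exponents along
all boundary components have real part at least $1/2$. This gives (ii).

\bigskip

{\bf Step 3:} {\it Statement {\rm (iii)} holds.}

\medskip

Let $\psi_1,\ldots,\psi_n$ be a basis of a non-zero subrepresentation of $M_T$.
Consider the differential operators with meromorphic coefficients which annihilate
all the $\psi_j$. Their symbols form a homogeneous ideal of codimension $n$. For
generic $\vx$ this gives an ideal $J_\vx\subset\C[\vp]$. It contains the ideal $J_+$
generated by the symmetric polynomials of positive degree.

Let $n_i$ be the dimension of $\C[\vp]/J_\vx$ in degree $i$. For homogeneous
polynomials $b_1,\ldots,b_n$, of which exactly $n_i$ have degree $i$, put
\[
W_b=\det\bigl[b_k(\partial)\psi_j\bigr]_{j,k=1}^n .
\]
The rows produced by operators of order less than $i$ span a space of dimension
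$n_0+\cdots+n_{i-1}$. Hence $W_b$ does not change if lower order terms are added to
the $b_k(\partial)$, and the $W_b$ are Pl\"ucker coordinates of $J_\vx$. They are
holomorphic on the universal cover of $X$, have moderate growth, and transform by
one character of $\pi_1(X)$. So $\vx\mapsto J_\vx$ is a rational map on $E^N$, and it
is $S_N$-equivariant.

At a generic point of the diagonal $x_1=x_2$ this map is regular. Its value $J$ there
is an ideal stable under $p_1\leftrightarrow p_2$. The odd part of $\C[\vp]/J$ is
$p_1-p_2$ times the even part, so its dimension $m$ is at most $n/2$. Choose a
homogeneous basis $b$ of $\C[\vp]/J$ consisting of $n-m$ even and $m$ odd polynomials.
Then $W_b$ has the lowest order along this diagonal among all the Pl\"ucker
coordinates.

Even polynomials are polynomials in $p_1+p_2$, $p_1p_2$, $p_3,\ldots,p_N$. In $W_b$ we
may represent $p_1p_2$ by $\partial_1\partial_2+\lambda(\lambda-1)\rho^{-2}$. The even
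polynomials then preserve the form (\ref{pair}), and each odd one lowers the order by
at most one. Consequently
\begin{equation}
\Re\,{\rm ord}_{x_1=x_2}W_b\geq n/2-m\geq0. \label{ord}
\end{equation}
The same holds along each diagonal and for each non-zero Pl\"ucker coordinate $W$. But
the residue divisor of $\dd\log W$ on $E^N$ is cohomologous to zero, so it has degree
zero. Hence $W$ has no zeros in $X$, and equality holds throughout (\ref{ord}).

The ratios of the non-zero Pl\"ucker coordinates therefore have no zeros or poles. So
$J_\vx=J$ is constant and $S_N$-stable. Moreover $m=n/2$ means that multiplication by
$p_1-p_2$ is injective on the even part of $\C[\vp]/J$. Thus $J$ is stable under all
divided differences.

Suppose $J\neq J_+$, and take a homogeneous $f\in J\setminus J_+$ of lowest degree.
This degree is positive. The divided differences of $f$ lie in $J_+$, so $f$ is
congruent to its symmetrization modulo $J_+$. Then $f\in J_+$, a contradiction. Hence
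$J=J_+$ and $n=N!$.

\bigskip

For the last two steps we need a theorem of Oblomkov. Let $\HH_\kappa$ be the quotient
of the group algebra of $\pi_1(X/S_N)$ by the relation in (\ref{Hecke}). It is the
double affine Hecke algebra of $GL_N$ at $q=1$ \cite{Ch}. Place the particles
$2,\ldots,N$ in a small disc around $0$. For an $\HH_\kappa$-module $M$, let $V(M)$ be
the subspace on which the half twists of these particles act by $\kappa$. Moving the
first particle makes $V(M)$ a representation of $\pi_1(E\setminus\{0\})$, given by two
matrices $A,B$. We use the following results from \cite{Ob}.

\medskip

(O1) {\it If $\kappa$ is not a root of unity, every irreducible $\HH_\kappa$-module has
dimension $N!$ and is the regular representation of the finite Hecke algebra. The map
$M\mapsto V(M)$ identifies the spectrum of the center, over which $\HH_\kappa$ is an
Azumaya algebra, with the variety of conjugacy classes of pairs $A,B\in GL_N$ such that
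\begin{equation}
\rank(AB-tBA)=1,\qquad t=\kappa^{-2}. \label{CM}
\end{equation}
In particular, for each braid $h$, $\tr_Mh$ is a regular function of $(A,B)$.}

\medskip

(O2) {\it The Demazure-Lusztig operators define modules $M(a,b)$ of dimension $N!$, for
$a,b\in(\C^\times)^N$ with distinct $a_j$. Their matrices are Laurent polynomials in
$\kappa$, $a_j$, $b_j$ and $a_j-a_k$. On $V(M(a,b))$ we have $A={\rm diag}(a)$, and $B$
is the Ruijsenaars Lax matrix. Up to a power of $\kappa$, the entry $B_{jj}$ is $b_j$
times a product of factors $(a_j-t^{\pm1}a_k)/(a_j-a_k)$.}

\bigskip

{\bf Step 4:} {\it If $\lambda\notin\R$, then $V(M_T)\cong V_T$.}

\medskip

The idea of restricting eigenfunctions to a line is taken from the trigonometric case
\cite{KMS}. By (\ref{pair}) and Hartogs' theorem, each $\psi\in V(M_T)$ has the form
\[
\psi(\vy)=\Delta(y_2,\ldots,y_N)^{1-\lambda}\phi(\vy),
\]
with $\phi$ holomorphic near $y_2=\cdots=y_N=0$. We claim that
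$f(w)=\phi(w,0,\ldots,0)$ satisfies $L_Tf=0$. On each of the two half planes the space
$V(M_T)$ depends holomorphically on $\lambda$, so we may assume that $\Re\lambda$ is
large and negative.

For small real $x_1>\cdots>x_N$ put
\[
f_\vx(w)=\int_{x_2}^{x_1}\dd y_2\cdots\int_{x_N}^{x_{N-1}}\dd y_N\,
K(\vx,\vy)^\lambda\psi(\vy),
\]
where $y_1$ is fixed by $\sum_j(y_j-x_j)=w$. The integrand vanishes to high order on the
boundary. For a test function $\varphi$ on a horizontal segment, partial integration and
Lemma~\ref{lemma1} give
\[
\int(L_T^t\varphi)f_\vx\,\dd w
=\int\psi\sum_{k=0}^ND_k^t(\vy)\bigl[(L_{N-k}^t\varphi)K^\lambda\bigr]\,\dd^Ny=0 .
\]
So $L_Tf_\vx=0$. Now scale $\vx$ to zero. After division by a power of the scale,
$f_\vx$ tends locally uniformly to a multiple of $f$. The multiple is non-zero, since by
the Dixon-Anderson integral \cite{An} it is a power of $\prod_{j<k}(x_j-x_k)$ times
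$\Gamma(1-\lambda)^N/\Gamma(N-N\lambda)$, up to a choice of branch. This proves the claim.

The map $\psi\mapsto f$ is a homomorphism $V(M_T)\to V_T$. By (O1) and Step~1 both spaces
have dimension $N$ and the second is irreducible. It remains to show that the map is not
zero. By (O1) there is a $\psi\neq0$ on which the half twists of all $N$ particles in a
disc act by $\kappa$. Then $\psi=\Delta(\vy)^{1-\lambda}\phi_0$ with $\phi_0$ holomorphic at
$\vy=0$. If $\phi_0$ vanishes there to order $k$, the leading exponent is
$(1-\lambda)\binom N2+k$. As $\lambda\notin\R$, (\ref{mu}) forces $k=0$, and so $f\neq0$.

\bigskip

{\bf Step 5:} {\it Statement {\rm (iv)} holds.}

\medskip

In the main case $\lambda=1/2$ we have $t=-1$, so (O1) does not apply. We extend the part
of it which we need. Let $\cY$ be the set of triples $(\kappa,A,B)$ satisfying (\ref{CM})
for which the pair $A,B$ is irreducible.

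\begin{lemma}
\label{lemma3}
For each braid $h$, the function $\tr_Mh$ in {\rm (O1)} extends to a holomorphic function
$f_h$ on $\cY$.
\end{lemma}

\begin{proof}
The commutator map to $SL_N$ is a submersion at irreducible pairs. So $\cY$ is smooth, and
its fibers over $\kappa$ have pure dimension $N^2+2N-1$. Call a point {\em good} if the
eigenvalues of $A$ satisfy $a_j/a_k\neq1,t$ for $j\neq k$. At a good point $B$ is a Cauchy
matrix in an eigenbasis of $A$. It is determined up to conjugation by its diagonal entries,
which are non-zero. By (O2), $f_h$ is a rational function which is regular at all good
points.

We show that the good points are dense in every fiber; cf.\ the additive case in
\cite{Wi}. The conjugacy classes of $A$ which are not good depend on at most $N-1$
parameters. So it is enough to show that the pairs (\ref{CM}) with $A$ in a fixed class
form a set of dimension at most $N^2+N-1$.

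Write $AB-tBA=vv'$ with a column $v$ and a row $v'$. Let $U$ and $U'$ be $\C^N$ with the
$\C[z]$-module structures given by $A$ and $tA$, and let $Z=U/\C[A]v$. The centralizer of
$A$ has finitely many orbits on vectors. The $GL_N$-orbit of $(A,v)$ has dimension
$N^2-\dim\Hom(Z,U)$. For fixed $(A,v)$ the equation is linear in $(B,v')$, and its cokernel
is dual to $\{G: GA=tAG,\ Gv=0\}=\Hom(Z,U')$. Allowing for the rescaling of $v$, we obtain
the dimension
\begin{equation}
N^2+N-1+\dim\Hom(Z,U')-\dim\Hom(Z,U). \label{dim}
\end{equation}
Since $B(tA)B^{-1}=A-vv'B^{-1}$, the module $Z$ is also a quotient of $U'$ by a cyclic
submodule. Let $m_{a,i}$, $n_{a,i}$, $n'_{a,i}$ count the Jordan blocks with eigenvalue $a$
and size at least $i$ in $Z$, $U$, $U'$. Then $n-m$ and $n'-m$ take only the values $0$ and
$1$. Therefore
\[
\dim\Hom(Z,U)=\sum_{a,i}mn=\sum_{a,i}\Bigl[m^2-\binom m2+\binom n2\Bigr],
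\]
and likewise for $U'$. The numbers $n'_{a,i}$ are a permutation of the $n_{a,i}$, so the
last two terms in (\ref{dim}) cancel.

If $f_h$ had a polar divisor, no component of it could lie in a fiber. So it would contain
a point outside the indeterminacy locus at which $\kappa$ is not a root of unity. Then $f_h$
would be unbounded on the nearby good points of that fiber, contrary to (O1).
\end{proof}

Now let $\Re\lambda=1/2$, and choose non-real $\lambda_n\to\lambda$. The representations
\[
M_n=(M_T^{\lambda_n})^\vee,\qquad M_n'=\overline{M_{T'^*}^{\bar\lambda_n}}
\]
are both modules over $\HH_{\kappa_n}$ with $\kappa_n=\ee^{-\pi\ii(1-\lambda_n)}$. They
converge to $M_T^\vee$ and $\overline{M_{T'^*}}$. The finite Hecke algebra is semisimple at
$\kappa_n$, so the functor $V$ commutes with duality and conjugation. By Step~4 and
(\ref{Lt}),
\[
V(M_n)\to V_T^\vee,\qquad V(M_n')\to\overline{V_{T'}^\vee}.
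\]
By hypothesis these limits are isomorphic, and by Step~1 they define points of $\cY$.
Lemma~\ref{lemma3} shows that $M_T^\vee$ and $\overline{M_{T'^*}}$ have the same character.
They are irreducible by Step~3, hence isomorphic. This completes the proof of
Lemma~\ref{lemma0}. \qed

\section{Final remarks}
\label{sec4}
{\bf 1.} The theorem has consequences for ordinary differential equations. On every elliptic
curve, and for every $N$, the set of real opers is countably infinite. Moreover, if two opers
$L_T$ and $L_{T'}$ have complex conjugate monodromy, then $T=T'$ and the monodromy is real.
This follows from Lemma~\ref{lemma0}(iv) and Theorem~\ref{thm1}(d),(b).

\bigskip

{\bf 2.} The operator $H_w$ is a complex elliptic version of the $Q$-operator in \cite{KMS},
and (\ref{Bax}) is its Baxter equation. For the Ruijsenaars model on the real torus,
commutativity of $Q$-operators was proved by Rains and Rosengren \cite{RR}. In our setting it
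was enough to prove the simpler identity (\ref{comm}), in which the powers of $\Delta(\vy)$
combine into a Jacobian.

\bigskip

{\bf 3.} We have treated the Hecke operators of the two extreme fundamental coweights, $H_w$
and $H_w^*$, realized on the component of degree zero. These already have simple spectrum. The
conjectures in \cite{EFK2} also concern the other coweights, the other components and other
local fields, and we prove nothing about these here. For the $k$-th fundamental coweight one
expects eigenvalues proportional to $\det[\partial^i\bar\partial^j\beta]_{i,j=0}^{k-1}$.

\begin{thebibliography}{EFK4}

\bibitem[AT]{AT} F.~Ambrosino and J.~Teschner, {\em Analytic Langlands correspondence from
SoV}, preprint (2025).

\bibitem[An]{An} G.~W.~Anderson, {\em A short proof of Selberg's generalized beta formula},
Forum Math. {\bf 3} (1991).

\bibitem[Be]{Be} F.~Beukers, {\em Unitary monodromy of Lam\'e differential operators}, Regul.
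Chaotic Dyn. {\bf 12} (2007).

\bibitem[BK]{BK} A.~Braverman and D.~Kazhdan, {\em Some examples of Hecke algebras for
two-dimensional local fields}, Nagoya Math. J. {\bf 184} (2006).

\bibitem[Ch]{Ch} I.~Cherednik, {\em Double affine Hecke algebras}, Cambridge University Press,
2005.

\bibitem[De]{De} P.~Deligne, {\em \'Equations diff\'erentielles \`a points singuliers
r\'eguliers}, Lecture Notes in Math. {\bf 163}, Springer, 1970.

\bibitem[DP]{DP} E.~D'Hoker and D.~H.~Phong, {\em Calogero-Moser systems in $SU(N)$
Seiberg-Witten theory}, Nuclear Phys. B {\bf 513} (1998).

\bibitem[EFK1]{EFK1} P.~Etingof, E.~Frenkel and D.~Kazhdan, {\em An analytic version of the
Langlands correspondence for complex curves}, arXiv:1908.09677.

\bibitem[EFK2]{EFK2} P.~Etingof, E.~Frenkel and D.~Kazhdan, {\em Hecke operators and analytic
Langlands correspondence for curves over local fields}, Duke Math. J. {\bf 172} (2023).

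\bibitem[EFK3]{EFK3} P.~Etingof, E.~Frenkel and D.~Kazhdan, {\em Analytic Langlands
correspondence for $PGL_2$ on $\PP^1$ with parabolic structures over local fields}, Geom. Funct.
Anal. {\bf 32} (2022).

\bibitem[EFK4]{EFK4} P.~Etingof, E.~Frenkel and D.~Kazhdan, {\em A general framework and
examples of the analytic Langlands correspondence}, Pure Appl. Math. Q. {\bf 20} (2024).

\bibitem[FM]{FM} W.~Fulton and R.~MacPherson, {\em A compactification of configuration spaces},
Ann. of Math. {\bf 139} (1994).

\bibitem[GG]{GG} I.~M.~Gelfand and M.~I.~Graev, {\em A duality theorem for general
hypergeometric functions}, Dokl. Akad. Nauk SSSR {\bf 289} (1986).

\bibitem[GN]{GN} A.~Gorsky and N.~Nekrasov, {\em Elliptic Calogero-Moser system from two
dimensional current algebra}, arXiv:hep-th/9401021.

\bibitem[HR]{HR} M.~Halln\"as and S.~Ruijsenaars, {\em Kernel functions and B\"acklund
transformations for relativistic Calogero-Moser and Toda systems}, J. Math. Phys. {\bf 53}
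(2012).

\bibitem[Ko]{Ko} M.~Kontsevich, {\em Notes on motives in finite characteristic}, Progr. Math.
{\bf 270}, Birkh\"auser, 2009.

\bibitem[KMS]{KMS} V.~B.~Kuznetsov, V.~V.~Mangazeev and E.~K.~Sklyanin, {\em $Q$-operator and
factorised separation chain for Jack polynomials}, Indag. Math. {\bf 14} (2003).

\bibitem[L1]{L1} E.~Langmann, {\em A method to derive explicit formulas for an elliptic
generalization of the Jack polynomials}, Contemp. Math. {\bf 417} (2006).

\bibitem[L2]{L2} E.~Langmann, {\em Second quantization of the elliptic Calogero-Sutherland
model}, Comm. Math. Phys. {\bf 247} (2004).

\bibitem[LOZ]{LOZ} A.~Levin, M.~Olshanetsky and A.~Zotov, {\em Hitchin systems -- symplectic
Hecke correspondence and two-dimensional version}, Comm. Math. Phys. {\bf 236} (2003).

\bibitem[NPS]{NPS} N.~Nekrasov, V.~Pestun and S.~Shatashvili, {\em Quantum geometry and quiver
gauge theories}, Comm. Math. Phys. {\bf 357} (2018).

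\bibitem[Ne]{Ne} T.~Nevins, {\em Mirabolic Langlands duality and the quantum Calogero-Moser
system}, Transform. Groups {\bf 14} (2009).

\bibitem[Ob]{Ob} A.~Oblomkov, {\em Double affine Hecke algebras and Calogero-Moser spaces},
Represent. Theory {\bf 8} (2004).

\bibitem[OS]{OS} T.~Oshima and H.~Sekiguchi, {\em Commuting families of differential operators
invariant under the action of a Weyl group}, J. Math. Sci. Univ. Tokyo {\bf 2} (1995).

\bibitem[RR]{RR} E.~Rains and H.~Rosengren, {\em $Q$-operators for the Ruijsenaars model},
arXiv:2503.18057.

\bibitem[R]{R} S.~N.~M.~Ruijsenaars, {\em Zero-eigenvalue eigenfunctions for differences of
elliptic relativistic Calogero-Moser Hamiltonians}, Theoret. and Math. Phys. {\bf 146} (2006).

\bibitem[Te]{Te} J.~Teschner, {\em Quantisation conditions of the quantum Hitchin system and the
real geometric Langlands correspondence}, arXiv:1707.07873.

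\bibitem[Wi]{Wi} G.~Wilson, {\em Collisions of Calogero-Moser particles and an adelic
Grassmannian}, Invent. Math. {\bf 133} (1998).

\end{thebibliography}

\end{document}
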